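\documentclass[a4paper,12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\PSH}{PSH}
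\DeclareMathOperator{\QM}{QM}
\DeclareMathOperator{\Ann}{Ann}

\title{Valuations computing the stability threshold of a transcendental class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\xi$ be a big $(1,1)$-class on a compact K\"ahler manifold $X$, and let $\psi$ be a quasi-plurisubharmonic function with $e^{-\psi}$ integrable. We prove that the stability threshold
$$\delta_\psi(\xi)=\inf_{\nu}\frac{A_X(\nu)-\nu(\psi)}{S(\xi;\nu)}$$
is attained by a valuation that is monomial on a modification of $X$. The same holds for the $\alpha$-invariant. Neither $X$, nor $\xi$, nor the singularity of $\psi$ is assumed to be algebraic. The main step is a descent theorem for valuations, which gives a global form of the weak Jonsson--Musta\c{t}\u{a} conjecture on every compact complex manifold.
\end{abstract}

\maketitle

\section{Introduction}

All complex manifolds below are connected and of positive dimension.

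\smallskip

Many invariants in K-stability are infima over divisorial valuations, and one wants a single valuation that realizes the infimum. Jonsson and Musta\c{t}\u{a} \cite{JM12} found such a valuation for the log canonical threshold of a graded sequence of ideals. Their weak conjecture, that it can be chosen quasi-monomial, was proved by Xu \cite{Xu20}. Blum \cite{Blu18} treated the normalized volume. Blum and Jonsson \cite{BJ20} treated the $\alpha$- and $\delta$-invariants of an ample line bundle, by taking a generic limit of filtrations of its section ring. For log Fano pairs, see also \cite{BLX22}.

\smallskip

These two invariants also make sense when there is no section ring. Darvas and Zhang \cite{DZ24} attached a threshold $\delta_\psi(\xi)$ to a big class $\xi$ on a compact K\"ahler manifold and a quasi-plurisubharmonic (qpsh) weight $\psi$. They showed that $\delta_\psi(\xi)>1$ implies the existence of a twisted K\"ahler--Einstein current. We solve the problem of the existence of a minimizer in this generality. The notation is explained in Section \ref{2}.

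\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold, $\xi\in H^{1,1}(X,\mathbb R)$ a big class, and $\psi$ a qpsh function with $e^{-\psi}\in L^1(X)$.

\smallskip

Then each of $\delta_\psi(\xi)$ and $\alpha_\psi(\xi)$ is computed by a quasi-monomial valuation over $X$.
\end{theorem}

Here \emph{quasi-monomial} has its global meaning: the valuation is monomial along a stratum of a simple normal crossing divisor on a modification of the whole of $X$. When $\xi$ is the class of an ample line bundle and $\psi=0$, the theorem follows from \cite{BJ20} and \cite{Xu20}. We know of no earlier result for transcendental classes.

\smallskip

As a consequence, the uniform hypothesis in \cite{DZ24} can be replaced by a strict inequality for each valuation.

\begin{corollary}\label{KE}
In the setting of Theorem \ref{main}, we have $\delta_\psi(\xi)>1$ if and only if $A_X(\nu)-\nu(\psi)>S(\xi;\nu)$ for every quasi-monomial valuation $\nu$ over $X$. In that case, for every smooth closed form $\eta\in c_1(X)-\xi$, there is a positive current $\Theta\in\xi$ with minimal singularities such that
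$$\mathrm{Ric}\,\Theta=\Theta+\eta+dd^c\psi.$$
\end{corollary}

The proof of Theorem \ref{main} rests on the following result, which needs no K\"ahler form.

\begin{theorem}\label{JM}
Let $X$ be a compact complex manifold, and let $\varphi_1\le\varphi_2\le\cdots$ be qpsh functions with $\lct(\varphi_k)\le1$ for all $k$.

\smallskip

Then there is a quasi-monomial valuation $\nu$ over $X$ with $\nu(\varphi_k)\ge A_X(\nu)$ for all $k$. In particular, the log canonical threshold of a qpsh function on $X$, if finite, is computed by a quasi-monomial valuation over $X$.
\end{theorem}

The outline is that of \cite{BJ20}. We pass from a minimizing sequence to a limit object, check that volumes do not drop and that log canonical thresholds do not rise, and extract a valuation from the limit. In place of filtrations we use plurisubharmonic envelopes, as in \cite{DZ24}. Their volumes are controlled by the contact set formulas of \cite{DDL18,DT21}.

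\smallskip

The difficulty lies in extracting the valuation. Following Jonsson and Musta\c{t}\u{a} \cite{JM14}, one can localize a ring of germs $\cO_{X,x}$ at the ideal of a subvariety $Z$ and apply the algebraic theory there. The valuation so obtained is defined only near $x$. In general such a valuation does not extend along $Z$ (Remark \ref{exp}), and $X$ may have no nonconstant meromorphic functions to which it could be restricted. Our main new ingredient, Theorem \ref{descent}, says that it does extend if its log discrepancy can be approximated on global models. A minimizer has this property.

\smallskip

We fix the notation in Section \ref{2} and prove the results in Section \ref{3}. In Section \ref{4} we show that Theorem \ref{JM} fails for divisorial valuations, and we state two problems that we leave open.

\section{Preliminaries}\label{2}

Let $X$ be a compact complex manifold of dimension $n$. We use the following conventions.
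\begin{itemize}
\item We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, and $\log|z|^2$ has Lelong number $1$. A qpsh function is never identically $-\infty$.
\item An \emph{ideal on $X$} is a nonzero coherent ideal sheaf.
\item A \emph{model} $(Y,E)$ is a projective bimeromorphic morphism $\pi\colon Y\to X$ from a manifold, together with a reduced simple normal crossing divisor $E$ containing the exceptional locus. We often write just $Y$.
\item A model $(Y',E')$ \emph{dominates} $(Y,E)$ if $Y'\to X$ factors through $Y$ and $E'$ contains the preimage of $E$.
\item A model $(Y,E)$ \emph{resolves} an ideal $\fa$ if $\fa\cO_Y$ is invertible and cosupported in $E$.
\end{itemize}
By Hironaka's theorem, any finite set of models is dominated by a model that resolves any given finite set of ideals.

\subsection{Valuations}
We refer to \cite{BFJ08,JM12,JM14} for this subsection. Let $(Y,E)$ be a model. A \emph{stratum} is a connected component $W$ of an intersection $E_1\cap\cdots\cap E_r$ of components of $E$, with $r\ge1$. Choose $y\in W$ and local equations $z_i$ of $E_i$ at $y$. For $a\in\mathbb R_{>0}^r$ and a qpsh function $\varphi$, put
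$$\nu_a(\varphi):=\sup\Big\{c\ge0\ \Big|\ \varphi\circ\pi\le c\max_i\frac{\log|z_i|^2}{a_i}+O(1)\text{ near }y\Big\}.$$
This number does not depend on $y$. We call $\nu_a$ a \emph{quasi-monomial valuation over $X$}. Its \emph{center} is $\pi(W)$, and its \emph{log discrepancy} is
$$A_X(\nu_a):=\sum_i a_i\big(1+\ord_{E_i}K_{Y/X}\big).$$
For an ideal $\fa$ with local generators $f_j$, put $\nu_a(\fa):=\nu_a(\log\sum|f_j|^2)$.

\smallskip

If $a$ is rational, then $\nu_a$ is \emph{divisorial}: it is a positive multiple of the generic Lelong number $\ord_F$ along a prime divisor $F$ on some model. The function $a\mapsto\nu_a(\varphi)$ is homogeneous and nondecreasing in each variable, hence continuous on $\mathbb R^r_{>0}$. Every quasi-monomial valuation satisfies
$$\nu(\varphi+\varphi')=\nu(\varphi)+\nu(\varphi'),\qquad \nu(\max\{\varphi,\varphi'\})=\min\{\nu(\varphi),\nu(\varphi')\}.$$

The valuations $\nu_a$ attached to all strata, together with the trivial valuation, form a finite cone complex $\QM(Y,E)$. Its subset $\{A_X\le1\}$ is compact. For a quasi-monomial valuation $\nu$, the \emph{retraction} $r_Y\nu\in\QM(Y,E)$ has weights $\nu(E_i)$ along the smallest stratum containing the center of $\nu$ on $Y$. It is trivial if there is no such stratum. Retractions are transitive and define continuous maps between the complexes. Moreover,
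\begin{equation}\label{retract}
A_X(r_Y\nu)\le A_X(\nu),\qquad (r_Y\nu)(\fa)\le\nu(\fa),
\end{equation}
and the second inequality is an equality if $Y$ resolves $\fa$.

\subsection{Multiplier ideal sheaves}
For a qpsh function $\varphi$, let $\cJ(\varphi)$ be the coherent ideal of germs $f$ such that $|f|^2e^{-\varphi}$ is locally integrable. Put
$$\lct(\varphi):=\sup\{c>0\mid e^{-c\varphi}\in L^1(X)\}\in(0,\infty].$$
By Demailly's approximation theorem (see \cite{Dem92,BFJ08,JM14}), we have
\begin{equation}\label{approx}
\nu(\varphi)-A_X(\nu)\le\nu(\cJ(\varphi))\le\nu(\varphi)
\end{equation}
for every quasi-monomial $\nu$, and
\begin{equation}\label{lct}
\lct(\varphi)=\inf_\nu\frac{A_X(\nu)}{\nu(\varphi)}.
\end{equation}
The infimum may be taken over divisorial or over quasi-monomial valuations. We also use two theorems on integrability.
\begin{itemize}
\item For a fixed smooth real $(1,1)$-form $\omega$, the function $\lct$ is lower semicontinuous in the $L^1$-topology on $\{\varphi\mid\omega+dd^c\varphi\ge0\}$ \cite{DK01}.
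\item If $e^{-\psi}\in L^1(X)$, then $\lct(\psi)>1$ \cite{Ber15}.
\end{itemize}

\subsection{The $S$-invariant of a big class}
In this subsection, $X,\xi,\psi$ are as in Theorem \ref{main}. Fix a smooth form $\theta\in\xi$. For $u\in\PSH(X,\theta)$, let $\theta_u^n$ denote the non-pluripolar Monge--Amp\`ere measure of \cite{BEGZ10}.

\begin{definition}
For a quasi-monomial valuation $\nu$ and $\tau\ge0$, put
$$\vol(\xi;\nu\ge\tau):=\sup\Big\{\int_X\theta_u^n\ \Big|\ u\in\PSH(X,\theta),\ \nu(u)\ge\tau\Big\},$$
where $\sup\varnothing=0$. Put $A_\psi(\nu):=A_X(\nu)-\nu(\psi)$ and
$$S(\xi;\nu):=\frac1{\vol(\xi)}\int_0^\infty\vol(\xi;\nu\ge\tau)\,d\tau,\qquad T(\xi;\nu):=\sup_{u\in\PSH(X,\theta)}\nu(u).$$
With $\nu$ running over the divisorial valuations, define
$$\delta_\psi(\xi):=\inf_\nu\frac{A_\psi(\nu)}{S(\xi;\nu)},\qquad\alpha_\psi(\xi):=\inf_\nu\frac{A_\psi(\nu)}{T(\xi;\nu)}.$$
\end{definition}

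For a prime divisor $F$ on a model, $\vol(\xi;\ord_F\ge\tau)=\vol(\pi^*\xi-\tau\{F\})$. Thus $\delta_\psi(\xi)$ is the threshold of \cite{DZ24}.

\begin{lemma}\label{bounds}
There is $C>0$ such that every quasi-monomial valuation $\nu$ satisfies
$$0<S(\xi;\nu)\le T(\xi;\nu)\le CA_\psi(\nu).$$
Moreover, $A_\psi(\nu)\ge\delta_\psi(\xi)S(\xi;\nu)$ and $A_\psi(\nu)\ge\alpha_\psi(\xi)T(\xi;\nu)$.
\end{lemma}

\begin{proof}
The first inequality follows from the openness of the big cone when $\nu$ is divisorial, and from monotonicity in the weights in general. The second is clear.

The set $\{u\in\PSH(X,\theta)\mid\sup u=0\}$ is compact, so $\lct$ has a positive lower bound on it. By \eqref{lct}, $T(\xi;\nu)\le C'A_X(\nu)$ for some constant $C'$. Since $\lct(\psi)>1$, we also have $A_X\le C''A_\psi$ for some constant $C''$. This gives the third inequality.

Finally, write $\nu=\nu_a$ and choose a rational vector $a'$ with $a\le a'\le(1+\varepsilon)a$. Replacing $a$ by $a'$ does not decrease $S$ or $T$, and it increases $A_\psi$ by at most $\varepsilon A_X(\nu)$. Letting $\varepsilon\to0$ proves the last assertion.
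\end{proof}

For $u\in\PSH(X,\theta)$, let $P[u]$ be the upper semicontinuous regularization of the supremum of all $u'\in\PSH(X,\theta)$ with $u'\le0$ and $u'\le u+O(1)$. By \cite[Theorem 3.8]{DDL18} and \cite{DT21}, respectively,
\begin{align}
\theta_{P[u]}^n&\le\mathbf 1_{\{P[u]=0\}}\theta^n,\label{contact1}\\
\mathbf 1_{\{u=0\}}\theta_u^n&=\mathbf 1_{\{u=0\}}\theta^n\qquad\text{if }u\le0.\label{contact2}
\end{align}

\subsection{The generic point of a subvariety}\label{generic}
Let $X$ again be any compact complex manifold. Let $Z\subsetneq X$ be an irreducible closed analytic subset of codimension $d$, and choose a smooth point $x\in Z$. Put $A:=\cO_{X,x}$, and let $\fp\subset A$ be the prime ideal of $Z$. Let $(R,\fm)$ be the completion of the strict henselization of $A_\fp$. Then
$$R\cong K[[t_1,\dots,t_d]],$$
where $K$ is an algebraically closed field of characteristic zero. Since $A$ is excellent, the homomorphism $A\to R$ is regular.

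\smallskip

Let $\pi\colon Y\to X$ be a model. By relative GAGA (see \cite[Appendix C]{AT19}), the germ of $Y$ along $\pi^{-1}(x)$ comes from a projective $A$-scheme $Y_A$, which has the same coherent sheaves and the same cohomology. For $y\in\pi^{-1}(x)$, the map $\cO_{Y_A,y}\to\cO_{Y,y}$ is faithfully flat and regular. Put $Y_R:=Y_A\otimes_AR$.

\smallskip

We obtain an exact functor $\mathcal F\mapsto\mathcal F_R$ on coherent sheaves. It commutes with supports, Fitting ideals, relative differentials and direct images between models. In particular, a closed complex subspace $V\subseteq Y$ gives a closed subscheme $V_R\subseteq Y_R$. The regularity of the two maps above and the Jacobian criterion give the following properties.
\begin{itemize}
\item If $V$ is smooth, then $V_R$ is regular. If $V$ has no embedded components, then neither has $V_R$.
\item If $N\subset V$ is a nowhere dense analytic subset, then $N_R$ is nowhere dense in $V_R$.
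\item Let $V'\to V$ be a morphism of such subspaces, induced by a morphism of models. If it is smooth outside an analytic subset $N\subset V'$, then $V'_R\to V_R$ is smooth outside $N_R$.
\end{itemize}

Thus $(Y_R,E_R)$ is a log smooth pair over $\Spec R$, and $K_{Y_R/R}=(K_{Y/X})_R$. On $\Spec R$ we use the quasi-monomial valuations, the log discrepancy $A_R$ and the retractions of \cite{JM12}. We again write $r_Y$ for the retraction to $(Y_R,E_R)$. The analogue of \eqref{retract} holds.

\smallskip

Let $\nu=\nu_a$ be monomial along a stratum $W$. A \emph{branch} of $\nu$ is the monomial valuation $w$ with weights $a$ at a generic point of $W_R$. If $\nu$ has center $Z$, then branches exist and are centered at $\fm$. A flat local map that carries a regular system of parameters to a regular system of parameters preserves monomial valuations. Hence a branch satisfies
\begin{equation}\label{branch}
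A_R(w)=A_X(\nu),\qquad w(\fa R)=\nu(\fa)\quad\text{for every ideal $\fa$ on $X$}.
\end{equation}
Every nontrivial element of $\QM(Y_R,E_R)$ is a branch of an element of $\QM(Y,E)$.

\smallskip

We need two inequalities from \cite[Section 5]{JM12}. Let $w$ be a quasi-monomial valuation centered at $\fm$. The first is Izumi's inequality
\begin{equation}\label{izumi}
w(f)\le A_R(w)\ord_\fm(f)\qquad(f\in R).
\end{equation}
For the second, let $c$ be the center of $w$ on $Y_R$. Suppose that $g\in\cO_{Y_R,c}$, together with the equations of the components of $E_R$ through $c$, is part of a regular system of parameters. Then $E_R+\operatorname{div}(g)$ has simple normal crossings at $c$, and therefore
\begin{equation}\label{gap}
A_R(w)\ge A_R(r_Yw)+w(g).
\end{equation}

Finally, we state Xu's theorem in the form we use.

\begin{theorem}[{\cite[Theorem 1.1]{Xu20}}]\label{xu}
Let $(\fa_p)_{p\ge1}$ be a graded sequence of $\fm$-primary ideals of $R$ with $\lct(\fa_p)\le1/p$ for all $p$.

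\smallskip

Then there is a quasi-monomial valuation $w$ centered at $\fm$ with $A_R(w)\le1$ and $w(\fa_p)\ge p$ for all $p$.
\end{theorem}

The theorem in \cite{Xu20} concerns algebraic varieties. It applies here because $\fm$-primary ideals come from $K[t_1,\dots,t_d]$, and log resolutions and log discrepancies are compatible with completion.

\section{Proof of the Main Theorem}\label{3}

We first prove the descent theorem, then Theorem \ref{JM}, and then Theorem \ref{main}.

\subsection{Descent of valuations}
We keep the notation of Subsection \ref{generic}. An ideal $\fq\subseteq R$ is called \emph{resolvable} if there is a model $(Y,E)$ of $X$ such that $\fq\cO_{Y_R}$ is invertible and cosupported in $E_R$.

\smallskip

If $\fq\fq'=\fn R$ for an ideal $\fq'\subseteq R$ and an ideal $\fn$ on $X$, then $\fq$ is resolvable. Indeed, a factor of an invertible ideal is invertible, so any model that resolves $\fn$ will do. The next lemma constructs such an $\fn$ as a product of conjugates.

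\begin{lemma}\label{norm}
Let $\cB$ be a coherent sheaf of commutative $\cO_X$-algebras with support $Z$. Write the artinian ring $\cB_R$ as a product $B_1\times\cdots\times B_k$ of local rings.

\smallskip

Then there is an ideal $\fn$ on $X$ with $\fn R=\prod_{j=1}^k\Ann_R(B_j)$.
\end{lemma}

\begin{proof}
For $z\in Z$, the stalk $\cB_z$ is finite over the henselian ring $\cO_{X,z}$, so it is a product of local rings. Let $\cC^\circ_z\subseteq\cB_z$ be the submodule generated by the idempotents. For an open set $U$, let $\cC(U)$ consist of the sections of $\cB(U)$ whose germ lies in $\cC_z^\circ$ for all $z$ in some dense open subset of $Z\cap U$. We claim that the subsheaf $\cC\subseteq\cB$ is coherent.

\smallskip

Fix $z_0\in Z$, and choose $N$ with $I_Z^N\cB=0$. Let $\Sigma\subset\cO_{X,z_0}$ be the set of germs that vanish identically on no local component of $Z$. Then
$$\Lambda:=\Sigma^{-1}(\cO_{X,z_0}/I_Z^N)\quad\text{and}\quad B:=\Sigma^{-1}\cB_{z_0}$$
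are artinian rings. In characteristic zero, $B_{\rm red}$ is finite \'etale over $\Lambda_{\rm red}$ and is generated by one element $\bar b$. Its rank is constant, equal to $k$, because $Z$ is irreducible. Lift the characteristic polynomial of $\bar b$ to a monic polynomial $P$ over $\Lambda$. The discriminant of $P$ is a unit. By Hensel's lemma, $\bar b$ lifts to a root $b\in B$ of $P$.

\smallskip

Clearing denominators, we find $h\in\Sigma$ and a neighborhood $U$ of $z_0$ with the following properties on $U\setminus\{h=0\}$. The section $b$ and the coefficients of $P$ are holomorphic, $P(b)=0$, the discriminant of $P$ is invertible along $Z$, and $b$ generates $\cB_{\rm red}$.

Let $z\in Z\cap U$ with $h(z)\ne0$. Over $\cO_{X,z}/I_Z^N$, the polynomial $P$ splits, and its roots $\rho_j$ have invertible differences. In each local factor of $\cB_z$, all but one of the elements $b-\rho_j$ are units, so the remaining one is zero. Different factors give different roots, since $b$ generates the reduction. Lagrange interpolation now gives
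\begin{equation}\label{idempotent}
\cO_{X,z}[b]=\cC_z^\circ.
\end{equation}

For large $M$, the sections $h^Mb^j$ with $0\le j<k$ generate a coherent subsheaf $\cC'\subseteq\cB|_U$. By \eqref{idempotent}, $\cC|_U/\cC'$ is the subsheaf of $\cB|_U/\cC'$ formed by the sections whose support has dimension less than $\dim Z$. This subsheaf is coherent \cite{ST71}, which proves the claim.

\smallskip

Now take $z_0=x$. Then $(\cC_x)_\fp=\Lambda[b]$, so $\cC_R=R[b]\subseteq\cB_R$. Since $R$ is strictly henselian, the proof of \eqref{idempotent} also applies over $R$. It shows that $\cC_R$ is generated by the idempotents of $\cB_R$, that is,
$$\cC_R\cong\bigoplus_{j=1}^kR/\Ann_R(B_j).$$
The zeroth Fitting ideal $\fn$ of $\cC$ has the required property.
\end{proof}

\begin{lemma}\label{kernel}
Let $\pi\colon Y\to X$ be a model. Let $V\subset Y$ be a closed complex subspace whose support $W$ is irreducible and satisfies $\pi(W)=Z$. Let $c$ be a generic point of $V_R$.

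\smallskip

Then $\ker(R\to\cO_{V_R,c})$ is resolvable.
\end{lemma}

\begin{proof}
The point $c$ does not lie in $N_R$ for any proper analytic subset $N\subset W$. Hence changing $Y$ and $V$ away from a dense Zariski open subset of $W$ does not change the $R$-algebra $\cO_{V_R,c}$. Take an embedded resolution of $W$, and replace $V$ by the primary component of its preimage along the strict transform of $W$. We may thus assume that $W$ is smooth and that $V$ has no embedded components.

Now $W_R$ is regular, so the irreducible components $V_1,\dots,V_k$ of $V_R$ are disjoint. They have no embedded points. Say $c\in V_1$. The coherent algebra $\cB:=\pi_*\cO_V$ has support $Z$, and
$$\cB_R=\prod_{j=1}^k H^0(V_j,\cO_{V_j})$$
is its decomposition into local rings. The first factor $B_1$ injects into $\cO_{V_R,c}$, so the kernel in question is $\Ann_R(B_1)$. By Lemma \ref{norm}, it is a factor of $\fn R$ for an ideal $\fn$ on $X$.
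\end{proof}

\begin{theorem}\label{descent}
Let $w$ be a quasi-monomial valuation on $\Spec R$ centered at $\fm$. Suppose that
\begin{equation}\label{hyp}
A_R(w)=\sup_YA_R(r_Yw),
\end{equation}
where $Y$ runs over the models of $X$.

\smallskip

Then $w$ is a branch of a quasi-monomial valuation over $X$.
\end{theorem}

\begin{proof}
For a model $Y$, let $c_Y\in Y_R$ be the center of $w$. Let $Z_Y\subseteq Y$ be the smallest closed analytic subset with $c_Y\in(Z_Y)_R$, endowed with its reduced structure. It exists because $Y$ is compact, and it is irreducible.

Suppose that $Y'$ dominates $Y$. By the minimality of $Z_{Y'}$, its image lies in $Z_Y$. By the minimality of $Z_Y$, that image is all of $Z_Y$. In the same way, $\pi(Z_Y)=Z$.

\smallskip

\noindent\textbf{Step 1.} We show that, for every model $Y$, the local ring of $(Z_Y)_R$ at $c_Y$ is a field.

\smallskip

Suppose not. Choose $g$ in the maximal ideal of $\cO_{Y_R,c_Y}$ whose class in the cotangent space of $(Z_Y)_R$ at $c_Y$ is nonzero. Then $w(g)>0$.

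Let $(Y',E')$ dominate $Y$. The surjection $Z_{Y'}\to Z_Y$ is smooth outside a proper analytic subset $N\subset Z_{Y'}$. By minimality, $c_{Y'}\notin N_R$. Hence $(Z_{Y'})_R\to(Z_Y)_R$ is smooth at $c_{Y'}$. A smooth morphism is injective on cotangent spaces, so $g$ has nonzero class in the cotangent space of $(Z_{Y'})_R$ at $c_{Y'}$.

Again by minimality, a component $E'_i$ of $E'$ with $c_{Y'}\in(E_i')_R$ contains $Z_{Y'}$. Its equation therefore has zero class in that cotangent space. It follows that $g$, together with the equations of these components, is part of a regular system of parameters of $\cO_{Y'_R,c_{Y'}}$. By \eqref{gap},
$$A_R(r_{Y'}w)\le A_R(w)-w(g).$$
This holds for every $Y'$ dominating $Y$, and $A_R(r_{Y'}w)$ is nondecreasing in $Y'$. This contradicts \eqref{hyp}.

\smallskip

\noindent\textbf{Step 2.} We show that all the ideals $\fa_s(w):=\{f\in R\mid w(f)\ge s\}$ are resolvable.

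\smallskip

These ideals have finite colength. Hence the values of $w$ on $R\setminus\{0\}$ form a sequence $0=s_0<s_1<\cdots$ tending to infinity. We prove that $\fa_{s_j}(w)$ is resolvable by induction on $j$. The case $j=0$ is trivial.

Suppose that $\fa_{s_j}(w)\cO_{Y_R}$ is invertible and cosupported in $E_R$. Put $c:=c_Y$, and let $(\cO_c,\fm_c)$ be the local ring of $Y_R$ at $c$. Each $(E_i)_R$ is regular, so its equation in $\cO_c$ is a prime element or a unit. Thus there is an effective divisor $D$ on $Y$, supported in $E$, such that
$$\fa_{s_j}(w)\cO_c=\cO_Y(-D)\cO_c.$$
Let $I\subset\cO_Y$ be the ideal of $Z_Y$. Step 1 says that $I\cO_c=\fm_c$. Choose $M$ with $Mw(\fm_c)>s_j$, and let $V\subset Y$ be the subspace defined by
$$I_V:=I\cdot\cO_Y(-D)+I^M.$$
Its support is $Z_Y$, and $c$ is a generic point of $V_R$.

Every element of $I_V\cO_c$ has value greater than $s_j$. Conversely, let $f\in R$ with $w(f)>s_j$, and let $e$ be an equation of $D$ at $c$. Then $w(e)=s_j$ and $f/e\in\cO_c$. Since $w(f/e)>0$, we have $f\in e\fm_c\subseteq I_V\cO_c$. Therefore
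$$\fa_{s_{j+1}}(w)=\ker(R\to\cO_{V_R,c}).$$
This ideal is resolvable by Lemma \ref{kernel}.

\smallskip

\noindent\textbf{Step 3.} We show that $w=r_Yw$ for some model $Y$.

\smallskip

Let $0\ne g\in R$. By Step 2, on every sufficiently high model $Y$ the ideal $\fa_{w(g)}(w)\cO_{Y_R,c_Y}$ is generated by a monomial in the equations of $E_R$. This monomial has value $w(g)$, so it differs from $g$ by a unit. We draw two conclusions, each valid on all sufficiently high models.
\begin{itemize}
\item[(1)] A given nonzero element of $\operatorname{Frac}R$ is a unit times a Laurent monomial at $c_Y$.
\item[(2)] A given quotient $f/g$, with $f,g\in R$ and $w(f)\ge w(g)$, lies in $\cO_{Y_R,c_Y}$.
\end{itemize}

Since $w$ is quasi-monomial, there is a regular local ring $Q$, essentially of finite type over $R$ and with the same fraction field, on which $w$ is monomial with positive weights in a regular system of parameters $y_1,\dots,y_r$. By (2), we can choose $Y$ with $Q\subseteq\cO_{Y_R,c_Y}$. By (1), we can also arrange that $(r_Yw)(y_i)=w(y_i)$ for all $i$.

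An element $f\in Q$ lies in the ideal generated by the monomials in the $y_i$ of value at least $w(f)$. As $r_Yw$ is nonnegative on $Q$, this gives $r_Yw\ge w$ on $Q$. On the other hand, $r_Yw\le w$ on $\cO_{Y_R,c_Y}$. Hence $w=r_Yw\in\QM(Y_R,E_R)$, and so $w$ is a branch of an element of $\QM(Y,E)$.
\end{proof}

\begin{remark}\label{exp}
Hypothesis \eqref{hyp} is needed even when $X$ is projective. Let $Z\subset\mathbb P^3$ be the line given by $z_1=z_2=0$ in an affine chart. Let $w$ be monomial in $(z_1,\,z_2-e^{z_3}z_1)$ with weights $(1,2)$. Its center on the blow-up of $Z$ is the graph of $e^{z_3}$, which is Zariski dense in the exceptional divisor. Thus $r_Yw=\ord_\fm$ on every model dominating this blow-up. The two sides of \eqref{hyp} are $3$ and $2$, and $w$ is not a branch.
\end{remark}

\subsection{Quasi-monomiality on a compact complex manifold}

\begin{proof}[Proof of Theorem \ref{JM}]
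The numbers $\lct(\varphi_k)$ increase to some $\lambda\in(0,1]$. It suffices to prove the theorem for the functions $\lambda\varphi_k$, so we assume $\lambda=1$.

\smallskip

\noindent\textbf{Step 1.} We replace the functions by ideals.

\smallskip

For a quasi-monomial valuation $\nu$, put $\Phi(\nu):=\inf_k\nu(\varphi_k)=\lim_k\nu(\varphi_k)$. By \eqref{lct}, $\Phi\le A_X$. We must find $\nu$ with $\Phi(\nu)=A_X(\nu)$.

For each integer $l\ge1$, the ideals $\cJ(l\varphi_k)$ increase with $k$. Since $X$ is compact, they are eventually equal to an ideal $\fb_l$. By \eqref{approx},
\begin{equation}\label{Phi}
l\Phi(\nu)-A_X(\nu)\le\nu(\fb_l)\le l\Phi(\nu).
\end{equation}
Choose $k$ with $\fb_l=\cJ(l\varphi_k)$. Then \eqref{approx} and \eqref{Phi} give $\Phi(\nu)\ge\nu(\varphi_k)-A_X(\nu)/l$ for all $\nu$. Since $\lct(\varphi_k)\le1$, it follows that $\sup_\nu\Phi(\nu)/A_X(\nu)\ge1-1/l$. As $l$ is arbitrary, there are quasi-monomial valuations $\nu_j$ with
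$$A_X(\nu_j)=1,\qquad\Phi(\nu_j)\to1.$$

\noindent\textbf{Step 2.} We find the center of the desired valuation.

\smallskip

Choose models $(Y_m,E_m)$, $m\ge2$, each dominating the previous one, such that $Y_m$ resolves $\fb_1,\dots,\fb_m$. Put
$$\mathcal K_m:=\{\mu\in\QM(Y_m,E_m)\mid A_X(\mu)\le1,\ \mu(\fb_l)\ge l-1\text{ for all }l\le m\}.$$
This set is compact. By \eqref{retract} and \eqref{Phi}, it contains every limit point of the sequence $(r_{Y_m}\nu_j)_j$, so it is nonempty. The retraction $r_{Y_m}$ maps $\mathcal K_{m+1}$ continuously into $\mathcal K_m$. Hence there are $\mu_m\in\mathcal K_m$ with $r_{Y_m}\mu_{m+1}=\mu_m$ for all $m$.

Each $\mu_m$ is nontrivial, because $\mu_m(\fb_2)\ge1$. The centers of the $\mu_m$ form a decreasing sequence of irreducible proper analytic subsets of $X$. They are therefore equal to a fixed $Z$ for all $m\ge m_0$. By \eqref{retract},
$$\mu_m(I_Z)\ge\mu_{m_0}(I_Z)=:\varepsilon>0\qquad(m\ge m_0).$$

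\noindent\textbf{Step 3.} We construct a quasi-monomial valuation at the generic point of $Z$.

\smallskip

Let $R$ be the ring attached to $Z$ in Subsection \ref{generic}. For $m\ge m_0$, choose a branch $w_m$ of $\mu_m$. By \eqref{branch} and \eqref{izumi},
$$\varepsilon\ord_\fm\le w_m\le\ord_\fm\quad\text{on }R.$$
Fix a nonprincipal ultrafilter $\mathcal U$ on the set of indices. The pointwise limit $w_\infty:=\lim_{\mathcal U}w_m$ is a valuation centered at $\fm$. Hence
$$\fa_p:=\{f\in R\mid w_\infty(f)\ge p\}\qquad(p\ge1)$$
is a graded sequence of $\fm$-primary ideals.

Ideals of $R$ are finitely generated, so $w_\infty(\fq)=\lim_{\mathcal U}w_m(\fq)$ for every nonzero ideal $\fq$. Applying this to $\fq=\fb_lR$ gives $\fb_lR\subseteq\fa_{l-1}$ for $l\ge2$. Applying it to $\fq=\fa_p$ gives
$$\lct(\fa_p)\le\lim_{\mathcal U}\frac{A_R(w_m)}{w_m(\fa_p)}\le\frac1p.$$
By Theorem \ref{xu}, there is a quasi-monomial valuation $w$ centered at $\fm$ with
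\begin{equation}\label{w}
A_R(w)\le1,\qquad w(\fb_lR)\ge l-1\quad(l\ge2).
\end{equation}

\noindent\textbf{Step 4.} We descend $w$ to $X$.

\smallskip

For $l\ge2$, the model $Y_l$ resolves $\fb_l$, so $(r_{Y_l}w)(\fb_lR)\ge l-1$. Thus $r_{Y_l}w$ is a branch of some $\mu\in\QM(Y_l,E_l)$ with $\mu(\fb_l)\ge l-1$. By \eqref{Phi},
$$1\ge A_R(w)\ge A_R(r_{Y_l}w)=A_X(\mu)\ge\Phi(\mu)\ge\frac{\mu(\fb_l)}l\ge1-\frac1l.$$
Hence $A_R(w)=1$ and \eqref{hyp} holds. By Theorem \ref{descent}, $w$ is a branch of a quasi-monomial valuation $\nu$ over $X$. Now \eqref{branch}, \eqref{Phi} and \eqref{w} give $A_X(\nu)=1$ and $\Phi(\nu)\ge1-1/l$ for all $l$. This proves the first assertion.

For the second, take $\varphi_k=\lct(\varphi)\,\varphi$ for all $k$ and use \eqref{lct}.
\end{proof}

\subsection{Limits of envelopes and proof of the main theorem}
Let $X,\xi,\psi$ be as in Theorem \ref{main}. For a divisorial valuation $\nu$ and $0<\tau<T(\xi;\nu)$, put
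$$u_{\nu,\tau}:=\sup\{u\in\PSH(X,\theta)\mid u\le0,\ \nu(u)\ge\tau\}.$$
The family on the right is stable under maxima. It is also closed in $L^1$, since Lelong numbers are upper semicontinuous. By Choquet's lemma, it contains the regularized supremum of each of its nonempty subfamilies. Consequently $u_{\nu,\tau}$ belongs to the family, and
\begin{equation}\label{model}
\sup_Xu_{\nu,\tau}=0,\qquad P[u_{\nu,\tau}]=u_{\nu,\tau},\qquad\int_X\theta^n_{u_{\nu,\tau}}=\vol(\xi;\nu\ge\tau).
\end{equation}
To see the last equality, we may assume $\nu=\ord_F$. Then $\pi^*(\theta+dd^cu_{\nu,\tau})-\tau[F]$ is a current with minimal singularities in $\pi^*\xi-\tau\{F\}$, so its non-pluripolar mass is the volume of that class.

\begin{lemma}\label{mass}
Suppose that $u_i\in\PSH(X,\theta)$ satisfy $P[u_i]=u_i$ and converge almost everywhere to $u\in\PSH(X,\theta)$. Then
$$\int_X\theta_u^n\ge\limsup_{i\to\infty}\int_X\theta_{u_i}^n.$$
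\end{lemma}

\begin{proof}
Let $(\theta^n)_+$ be the positive part of the smooth signed measure $\theta^n$. We have $u\le0$, and $\limsup_i\mathbf 1_{\{u_i=0\}}\le\mathbf 1_{\{u=0\}}$ almost everywhere. By \eqref{contact1} and Fatou's lemma,
$$\limsup_i\int_X\theta_{u_i}^n\le\limsup_i\int_{\{u_i=0\}}(\theta^n)_+\le\int_{\{u=0\}}(\theta^n)_+.$$
By \eqref{contact2}, $\theta^n$ agrees on $\{u=0\}$ with the positive measure $\theta_u^n$. So the last integral is at most $\int_X\theta_u^n$.
\end{proof}

The next statement treats both invariants at once.

\begin{theorem}\label{dominate}
Let $\nu_i$ be divisorial valuations with $A_\psi(\nu_i)=1$. Suppose that $S(\xi;\nu_i)\to S_\infty$ and $T(\xi;\nu_i)\to T_\infty>0$.

\smallskip

Then there is a quasi-monomial valuation $\nu$ over $X$ with
$$A_\psi(\nu)=1,\qquad S(\xi;\nu)\ge S_\infty,\qquad T(\xi;\nu)\ge T_\infty.$$
\end{theorem}

\begin{proof}
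Enumerate the rational numbers in $(0,T_\infty)$ as $\tau_1,\tau_2,\dots$.

\smallskip

\noindent\textbf{Step 1.} We take limits of the envelopes.

\smallskip

For each $j$, the function $u_{i,j}:=u_{\nu_i,\tau_j}$ is defined for large $i$ and has supremum $0$. By compactness, we may pass to a diagonal subsequence such that, for every $j$, the functions $u_{i,j}$ converge in $L^1$ and almost everywhere to some $u_j\in\PSH(X,\theta)$. By \eqref{model} and Lemma \ref{mass},
\begin{equation}\label{masses}
\int_X\theta_{u_j}^n\ge\limsup_i\vol(\xi;\nu_i\ge\tau_j).
\end{equation}

\noindent\textbf{Step 2.} We find the valuation. Put
$$\varphi_{i,k}:=\psi+\max_{j\le k}\frac{u_{i,j}}{\tau_j},\qquad\varphi_k:=\psi+\max_{j\le k}\frac{u_j}{\tau_j}.$$
Since $\nu_i(u_{i,j})\ge\tau_j$, we have
$$\nu_i(\varphi_{i,k})\ge\nu_i(\psi)+1=A_X(\nu_i).$$
Thus $\lct(\varphi_{i,k})\le1$. For fixed $k$, the functions $\varphi_{i,k}$ are plurisubharmonic with respect to a single K\"ahler form, and they converge to $\varphi_k$ in $L^1$. By the semicontinuity theorem of \cite{DK01}, $\lct(\varphi_k)\le1$.

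The sequence $\varphi_k$ is increasing. Theorem \ref{JM} therefore gives a quasi-monomial valuation $\nu$ with $\nu(\varphi_k)\ge A_X(\nu)$ for all $k$. By Lemma \ref{bounds}, we may rescale it so that $A_\psi(\nu)=1$. The inequalities then become
\begin{equation}\label{orders}
\nu(u_j)\ge\tau_j\qquad\text{for all }j.
\end{equation}
In particular, $T(\xi;\nu)\ge T_\infty$.

\smallskip

\noindent\textbf{Step 3.} We compare the volumes. Consider the nonincreasing functions
$$G(\tau):=\vol(\xi;\nu\ge\tau),\qquad H(\tau):=\limsup_i\vol(\xi;\nu_i\ge\tau).$$
By \eqref{masses} and \eqref{orders}, $G(\tau_j)\ge H(\tau_j)$ for all $j$. Letting $\tau_j$ increase to $\tau$, we get $G(\tau)\ge H(\tau)$ at every continuity point $\tau\in(0,T_\infty)$ of $G$. For $\tau>T_\infty$ we have $H(\tau)=0$. Hence $G\ge H$ almost everywhere.

The functions $\tau\mapsto\vol(\xi;\nu_i\ge\tau)$ are bounded by $\vol(\xi)$. By Lemma \ref{bounds}, they vanish for $\tau>C$. So Fatou's lemma gives
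$$S(\xi;\nu)\ge\frac1{\vol(\xi)}\int_0^\infty H(\tau)\,d\tau\ge\limsup_iS(\xi;\nu_i)=S_\infty.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{bounds}, both invariants are positive and finite. Choose divisorial valuations $\nu_i$ with $A_\psi(\nu_i)=1$ and $S(\xi;\nu_i)\to1/\delta_\psi(\xi)$. After passing to a subsequence, $T(\xi;\nu_i)$ converges to a positive number. Theorem \ref{dominate} gives a quasi-monomial valuation $\nu$ with
$$\frac{A_\psi(\nu)}{S(\xi;\nu)}\le\delta_\psi(\xi),$$
and equality holds by Lemma \ref{bounds}. For $\alpha_\psi(\xi)$, start instead from a sequence with $T(\xi;\nu_i)\to1/\alpha_\psi(\xi)$ and argue in the same way.
\end{proof}

\begin{proof}[Proof of Corollary \ref{KE}]
If $\delta_\psi(\xi)>1$, the strict inequalities follow from Lemma \ref{bounds}. For the converse, apply the strict inequality to the minimizer given by Theorem \ref{main}. The last assertion is then the existence theorem of \cite{DZ24}.
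\end{proof}

\section{Questions}\label{4}

The valuation in Theorem \ref{JM} cannot always be chosen divisorial.

\begin{example}
Let $z_1,z_2$ be coordinates centered at a point $x$ of a compact surface. Let $\varphi$ be a qpsh function that is locally bounded away from $x$ and equals
$$(1+\sqrt2)\max\Big\{\log|z_1|^2,\ \frac{\log|z_2|^2}{\sqrt2}\Big\}$$
near $x$. A valuation $\nu$ with $\nu(\varphi)>0$ is centered at $x$, and
$$\nu(\varphi)=(1+\sqrt2)\min\Big\{\nu(z_1),\frac{\nu(z_2)}{\sqrt2}\Big\}\le\nu(z_1)+\nu(z_2)\le A_X(\nu).$$
Equality holds for the monomial valuation with weights $(1,\sqrt2)$, so $\lct(\varphi)=1$. Equality forces $\nu(z_2)=\sqrt2\,\nu(z_1)$, which is impossible for a divisorial valuation.
\end{example}

Our results are limited to manifolds. We used smoothness to identify $R$ with a power series ring, so that Xu's theorem applies. A singular analytic germ need not be algebraic. Passing to a resolution does not help directly, since it introduces a boundary with negative coefficients.

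\begin{question}
Does Theorem \ref{main} hold on compact K\"ahler spaces with klt singularities?
\end{question}

For polarized projective families, Blum and Liu \cite{BL22} proved that $\alpha$ and $\delta$ are lower semicontinuous in the Zariski topology. Our limits of envelopes are taken in the $L^1$-topology and do not yield a statement of this kind.

\begin{question}
Let $\mathcal X\to B$ be a proper holomorphic submersion with connected fibers, and let $\xi$ be a K\"ahler class on $\mathcal X$. Is $\{b\in B\mid\delta_0(\xi|_{\mathcal X_b})\le c\}$ an analytic subset of $B$ for every $c$?
\end{question}

\end{document}
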